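\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\title{Soliton resolution up to twice the ground state for 3D nonlinear Schr\"odinger equations with a focusing quintic term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study radial solutions to the focusing quintic and cubic-quintic Schr\"odinger equations on $\R^3$ which stay bounded in the energy space. We assume that the solution is eventually less than twice as large as the Aubin--Talenti function $W$, either in $\dot H^1$ or in the supremum norm with weight $|x|^{1/2}$. The second condition does not restrict the energy. We prove that blowup in finite time occurs by the concentration of exactly one copy of $W$. For the quintic equation, we also prove that a global solution either scatters or splits into a free wave and one copy of $W$. Both decompositions hold in continuous time. The main tool is a new monotonicity formula, which plays the role of the energy dissipation of a heat flow.
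\end{abstract}

\section{Introduction}

We consider radial solutions to
\begin{equation}\label{nls}
i\p_t\psi+\Delta\psi+\mu|\psi|^2\psi+|\psi|^4\psi=0
\qquad\mbox{in $\R\times\R^3$},
\end{equation}
where $\mu\in\R$. The choice $\mu=1$ gives the focusing cubic-quintic equation. The choice $\mu=0$ gives the energy critical equation, which governs \eqref{nls} at small scales for every $\mu$. The energy space is $X:=\dot H^1_{\rm rad}(\R^3)$ if $\mu=0$, and $X:=H^1_{\rm rad}(\R^3)$ otherwise. We use the following standard facts (see \cite{Caz,TV,TVZ}).
\begin{enumerate}
\item[(L1)] Each $\psi_0\in X$ generates a unique maximal solution $\psi$ in $C(I_{\max};X)\cap L^{10}_{\rm loc}(I_{\max};L^{10})$, where $I_{\max}=(-T^-_{\max},T^+_{\max})$. The energy is conserved, and so is the mass when it is finite.
\item[(L2)] Let $\psi_{0,n}\to\psi_0$ in $X$, and let $I\subset I_{\max}$ be compact. Then the corresponding solutions exist on $I$ for large $n$ and converge to $\psi$ in $C(I;X)$.
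\item[(L3)] If $\psi_0\in H^3$, then $\psi\in C(I_{\max};H^3)\cap C^1(I_{\max};H^1)$. We call such a solution \textit{regular}.
\end{enumerate}

When $\mu=0$, the ground state of \eqref{nls} is the static solution
\[
W(x):=\Big(1+\frac{|x|^2}{3}\Big)^{-\frac12}.
\]
We put $W_\lambda:=\lambda^{-1/2}W(\cdot/\lambda)$ and $\mathcal O(W):=\{e^{i\theta}W_\lambda\colon\theta\in\R,\ \lambda>0\}$. Note that
\begin{equation}\label{const}
\|\nabla W\|_{L^2}^2=\frac{3\sqrt3\,\pi^2}{4},\qquad
\big\||x|^{\frac12}W\big\|_{L^\infty}^2=\frac{\sqrt3}{2}.
\end{equation}

We first review what is known for $\mu=0$. Kenig and Merle \cite{KM} treated radial solutions with energy below that of $W$, and Duyckaerts and Merle \cite{DM} classified those with the same energy as $W$. On the scattering side, the radial assumption was recently removed by Su and Zhao \cite{SZ} and by Chen and Wang \cite{CW}. Nakanishi and Roy \cite{NR} studied radial solutions whose energy exceeds that of $W$ by a small, non-explicit amount, by means of a one-pass theorem in the style of Nakanishi and Schlag \cite{NS}. One of their scenarios is that the solution is trapped near $\mathcal O(W)$. Trapped solutions whose scale degenerates were constructed by Ortoleva and Perelman \cite{OP} in infinite time and by Schmid \cite{Sch} in finite time.

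For $\mu=1$ and low frequencies, Hamano, Kikuchi and Watanabe \cite{HKW} classified the radial threshold solutions, and Akahori, Ibrahim, Kikuchi and Nawa \cite{AIKN1} described the dynamics slightly above the threshold. At high frequencies there is no ground state, and the threshold is determined by $W$ (see \cite{AIKN2}). For $\mu=-1$, see \cite{AMZ}.

All of these classifications stop at the threshold or very close to it. They are motivated by the soliton resolution conjecture, which predicts that a bounded solution of any size splits into solitons and radiation. For the radial energy critical wave equation, the conjecture was first proved for blowup solutions with small excess over $W$ \cite{DKM1}, and then in general \cite{DKM2,JL}. For non-integrable Schr\"odinger equations with power nonlinearities, the large data theorems \cite{Tao,LS,HJW} separate the radiation from the rest of the solution, but they do not identify the rest.

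Our main result identifies it in an explicit range far from the threshold.

\begin{theorem}\label{main}
Let $\psi$ be a radial solution to \eqref{nls}, put $T:=T^+_{\max}$, and suppose that $\sup_{0\le t<T}\|\nabla\psi(t)\|_{L^2}<\infty$. Assume one of the following:
\begin{enumerate}
\item[\rm(A)] $\displaystyle\limsup_{t\to T}\|\nabla\psi(t)\|_{L^2}\le2\|\nabla W\|_{L^2}$.
\item[\rm(B)] $\displaystyle\limsup_{t\to T}\big\||x|^{\frac12}\psi(t)\big\|_{L^\infty(|x|<r_0)}<2\big\||x|^{\frac12}W\big\|_{L^\infty}$ for some $r_0\in(0,\infty]$, where we require $r_0=\infty$ if $T=\infty$.
\end{enumerate}
Then, the following hold.
\begin{enumerate}
\item[\rm(i)] Let $T<\infty$ and $\mu\in\R$. There exist $\psi^*\in X$, $\theta(t)\in\R$ and $\lambda(t)>0$ such that
\[
\lim_{t\to T}\big\|\psi(t)-\psi^*-e^{i\theta(t)}W_{\lambda(t)}\big\|_{\dot H^1}=0,
\qquad\lim_{t\to T}\frac{\lambda(t)}{\sqrt{T-t}}=0.
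\]
\item[\rm(ii)] Let $T=\infty$ and $\mu=0$. There exist $\phi_+\in X$, $J\in\{0,1\}$, $\theta(t)\in\R$ and $\lambda(t)>0$ such that
\[
\lim_{t\to\infty}\big\|\psi(t)-e^{it\Delta}\phi_+-Je^{i\theta(t)}W_{\lambda(t)}\big\|_{\dot H^1}=0,
\qquad\lim_{t\to\infty}\frac{\lambda(t)}{\sqrt t}=0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[\rm(i)] Condition {\rm(B)} allows arbitrarily large energy. By the radial Sobolev inequality, it is also necessary for the conclusions. So for $\mu=0$, the soliton resolution of a bounded radial solution is equivalent to the pointwise bound {\rm(B)}.
\item[\rm(ii)] We do not prove the full radial conjecture, since we cannot exclude bounded solutions which violate {\rm(B)}. The size condition enters only through Lemma \ref{lem-coer}. Nor do we determine the asymptotics of global solutions when $\mu\ne0$, where standing waves can occur.
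\end{enumerate}
\end{remark}

Theorem \ref{main} is derived from a space-time estimate. For radial $u$, let $\mathcal Au(x)$ be the mean value of $u$ over the ball of radius $|x|$ centered at the origin.

\begin{theorem}\label{main-diss}
Let $M>0$, $\kappa\in(0,1)$ and $r_0\in(0,\infty]$. Let $\psi$ be a radial solution to \eqref{nls} on an interval $I$. Suppose that for each $t\in I$ we have $\|\nabla\psi(t)\|_{L^2}\le M$, and
\begin{equation}\label{hyp}
\|\nabla\psi(t)\|_{L^2}^2\le4\sqrt{21}\,\pi\kappa
\qquad\mbox{or}\qquad
\sup_{0<|x|<r_0}|x||\psi(t,x)|^2\le2\sqrt3\,\kappa .
\end{equation}
Then
\[
\int_I\int_{\R^3}|\p_t\mathcal A\psi|^2\,dx\,dt\le C(M,\kappa)\big(1+(\mu^2+r_0^{-2})|I|\big),
\]
where the term containing $|I|$ is absent if $\mu=0$ and $r_0=\infty$.
\end{theorem}

This resembles the bound on $\iint|\p_tu|^2$ for the nonlinear heat equation. Some averaging is needed, because $\p_t\psi$ is not square integrable even for a free wave.

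\begin{corollary}\label{cor}
Let $\mu=0$, and let $\psi$ be a radial solution to \eqref{nls}.
\begin{enumerate}
\item[\rm(i)] If $\limsup_{t\to T^+_{\max}}\dist_{\dot H^1}(\psi(t),\mathcal O(W))<\|\nabla W\|_{L^2}$, then the conclusion of Theorem \ref{main} holds, with $J=1$ in the global case.
\item[\rm(ii)] Assume the hypotheses of Theorem \ref{main-diss} with $I=I_{\max}$ and $r_0=\infty$. Suppose either that $\psi$ is periodic in time up to a phase, or that $\dist_{\dot H^1}(\psi(t),\mathcal O(W))$ has lower limit $0$ at both ends of $I_{\max}$. Then $\psi$ is independent of $t$ and belongs to $\mathcal O(W)\cup\{0\}$.
\end{enumerate}
\end{corollary}

Part (i) gives the asymptotic behavior of all the trapped solutions in \cite{NR}. The zero solution shows that its radius is optimal. Part (ii) is a no-return statement which allows large excursions from $\mathcal O(W)$.

Let us describe the proof. The usual virial functional changes sign near $W$, so it cannot detect convergence to $W$. We work instead in the variable $s=\log|x|$, and use a functional of third order modeled on the fourth conserved quantity of the cubic equation on the line \cite{ZS}. For one value of its nonlinear coefficient, its time derivative is exactly a quadratic form in the \textit{residual} $\Delta\psi+|\psi|^4\psi$ when $\mu=0$. This form is positive under \eqref{hyp}.

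The functional is not defined on the energy space. We remove its unbounded part by subtracting a second quadratic form in the residual, which preserves the structure of the derivative. The resulting estimate shows that the residual scatters. Hence $\psi(t)$, minus its radiation, is a Palais--Smale family, and an elliptic argument concludes the proof.

Several auxiliary ideas are borrowed. Bounded functions of the dilation generator are familiar propagation observables (see \cite{LS}), and virial estimates for a transformed unknown appear in Martel \cite{Mar}. The passage from smoothing to scattering is due to Kato \cite{Kato}, and the description of Palais--Smale sequences to Struwe \cite{Str}. The use of a Pohozaev identity against towers of bubbles comes from the scalar curvature problem (see \cite{Li}).

The plan is as follows. Section \ref{sec-log} introduces the logarithmic variable and two facts about almost static functions. Section \ref{sec-mono} contains the monotonicity formula and the proof of Theorem \ref{main-diss}. In Section \ref{sec-scat} we show that the residual scatters, and in Section \ref{sec-proof} we prove Theorem \ref{main} and Corollary \ref{cor}. The Appendix proves a compactness result stated in Section \ref{sec-log}.

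\medskip
\noindent\textbf{Notation.}
\begin{enumerate}
\item[(i)] From now on, $L^q$ and $H^\sigma$ are spaces of complex functions of $s\in\R$ unless $\R^3$ is indicated. A prime on such a function means $\p_s$. We put $D:=-i\p_s$ and $\|f\|_{H^\sigma}:=\|(1+D^2)^{\sigma/2}f\|_{L^2}$, and $\hat f(\tau)$ is the unitary Fourier transform.
\item[(ii)] $\la f,g\ra:=\re\int_\R f\bar g\,ds$. The same symbol denotes the pairing of $H^{-\sigma}$ with $H^\sigma$. Gradients of functionals are taken with respect to it.
\item[(iii)] We use without comment that $H^1\subset L^\infty$, that $H^{1/4}\subset L^4$, and that multiplication by an $H^1$ function is bounded on $H^\sigma$ for $|\sigma|\le1$.
\end{enumerate}

\section{Properties of the ground state in the logarithmic variable}\label{sec-log}

\subsection{Change of variables}

To a radial function $\psi$ we associate
\[
y(s):=e^{s/2}\psi(e^s),\qquad z:=|y|^2,\qquad k:=\im(\bar yy').
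\]
With $L:=D^2+\frac14$, we have
\[
\|\nabla\psi\|^2_{L^2(\R^3)}=4\pi\la Ly,y\ra,\qquad
\big\||x|^{-1}\psi\big\|^2_{L^2(\R^3)}=4\pi\|y\|_{L^2}^2,\qquad
|x||\psi|^2=z .
\]
Thus $\psi\mapsto y$ is an isomorphism from $\dot H^1_{\rm rad}(\R^3)$ onto $H^1$. It sends $W_\lambda$ to $w(\cdot-\log\lambda)$, where $w(s):=e^{s/2}(1+e^{2s}/3)^{-1/2}$. We put
\[
N(y):=z^2y,\qquad G(y):=-Ly+N(y),\qquad g:=G(y),\qquad f:=e^{-s}g .
\]
Since $f=|x|^{3/2}(\Delta\psi+|\psi|^4\psi)$, the equation \eqref{nls} becomes
\begin{equation}\label{eq-y}
e^s\p_ty=h,\qquad h:=if+i\mu zy .
\end{equation}
A regular solution satisfies $y\in C^1(I_{\max};H^1)$ and $f,h\in C(I_{\max};L^2)$.

The differential of $N$ at $y$ is
\[
V\eta:=z^2\eta+4z\re(\bar y\eta)y .
\]
Identifying $\mathbb C$ with $\R^2$, we regard $V$ as a real symmetric matrix with entries in $H^1$.

We need a rule for moving the weight $e^{-s}$ through a Fourier multiplier. Let $p$ be bounded and holomorphic in $\{|\im\tau|<\frac32\}$. Then
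\begin{equation}\label{shift}
e^{-s}p(D)\eta=p(D-i)(e^{-s}\eta)\qquad\mbox{whenever $\eta,\ e^{-s}\eta\in H^{-1}$}.
\end{equation}
For $\eta\in C_c^\infty$, this is a shift of contour in the Fourier inversion formula. The general case follows by truncation and mollification.

\subsection{Almost static functions}

The first fact is the radial case of Struwe's theorem \cite{Str}. As our functions are complex valued, we include a proof in Appendix \ref{app}.

\begin{proposition}\label{prop-ps}
\begin{enumerate}
\item[\rm(i)] If $y\in H^1\setminus\{0\}$ and $G(y)=0$, then $y=e^{i\theta}w(\cdot-s_0)$ for some $\theta,s_0\in\R$.
\item[\rm(ii)] If $y\in H^1$ and $\eta_n\rightharpoonup0$ in $H^1$, then $G(y+\eta_n)-G(y)-G(\eta_n)\to0$ in $L^2$.
\item[\rm(iii)] Let $\{y_n\}$ be bounded in $H^1$ with $G(y_n)\to0$ in $H^{-1}$. Along a subsequence, there exist $J\ge0$, $\theta_j\in\R$ and $s_{j,n}\in\R$ such that $s_{j+1,n}-s_{j,n}\to\infty$ and
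\[
y_n-\sum_{j=1}^Je^{i\theta_j}w(\cdot-s_{j,n})\to0\qquad\mbox{in $H^1$}.
\]
\end{enumerate}
\end{proposition}

The second fact says that a function with two humps has a large residual at the scale of the outer hump.

\begin{proposition}\label{prop-two}
For each $M>0$, there exists $\varepsilon_0>0$ with the following property. Suppose that $\|y\|_{H^1}\le M$ and $f\in H^{-1}$, and that there are $s_1<s_0<s_2$ with
\[
z(s_1)\ge\tfrac12,\qquad z(s_0)\le\tfrac14,\qquad z(s_2)\ge\tfrac12 .
\]
Then $e^{s_2}\|f\|_{H^{-1}}\ge\varepsilon_0$.
\end{proposition}

\begin{proof}
The statement is invariant under translations of $y$, so we take $s_2=0$. We suppose that $\varepsilon:=\|f\|_{H^{-1}}$ is small in terms of $M$ and derive a contradiction. Constants depend only on $M$.

\textbf{(Step 1).} Put $\eta:=(1+\p_s)^{-1}f$, $q:=e^s\eta$ and $p:=y'-q$. Then $\|\eta\|_{L^2}=\varepsilon$ and $q'=g$, so that
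\[
y'=p+q,\qquad p'=\tfrac14y-z^2y .
\]
In particular $p\in H^1(-\infty,0)$. The function $\rho:=(|p|^2+z/4)^{1/2}$ satisfies
\[
(\rho^2)'=(1-2z^2)\re(\bar yp)+\tfrac12\re(\bar yq),
\]
and hence $|\rho'|\le(\frac12+z^2)\rho+\frac12|q|$. Since $\int z^2\,ds\le C$, Gronwall's inequality gives
\[
\rho(\sigma)\le Ce^{|\sigma-s|/2}\rho(s)+C\Big|\int_s^\sigma e^{|\sigma-\xi|/2}e^{\xi}|\eta(\xi)|\,d\xi\Big|
\qquad(s,\sigma\le0).
\]
We first take $\sigma=0$. Then $\rho(0)^2\ge\frac18$ and the integral is at most $\varepsilon$, so
\begin{equation}\label{rho1}
\rho(s)\ge ce^{s/2}\qquad(s\le0).
\end{equation}
Next we take $\sigma<s$. The integral is now at most $\varepsilon e^se^{(s-\sigma)/2}$. By \eqref{rho1},
\begin{equation}\label{rho2}
\rho(\sigma)\le Ce^{(s-\sigma)/2}\rho(s)\qquad(\sigma\le s\le0).
\end{equation}

\textbf{(Step 2).} Consider
\[
\Xi:=|p|^2-\tfrac14z+\tfrac13z^3+i\im(\bar yp).
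\]
It tends to $0$ as $s\to-\infty$, and $\Xi'=(2z^2-\frac12)\re(\bar yq)+i\im(\bar qp)$. So $|\Xi'|\le C\rho|q|$. From \eqref{rho2} and \eqref{rho1},
\[
|\Xi(s)|\le C\varepsilon e^s\rho(s)\le C\varepsilon\rho(s)^2\qquad(s\le0).
\]
We also have the algebraic identity
\[
\big|\Xi-\tfrac13z^3\big|^2+\big(\re(\bar yp)\big)^2=\rho^4 .
\]
Where $z\le\frac12$, we have $z^3\le z/4\le\rho^2$. It follows that $\re(\bar yp)\neq0$ at every $s\le0$ with $z(s)\le\frac12$.

Let $(\alpha,\beta)\subset(s_1,0)$ be the component of $\{z<\frac12\}$ containing $s_0$. The continuous function $\re(\bar yp)$ has a fixed sign there. Moreover,
\[
z'=2\re(\bar yp)+2\re(\bar yq),\qquad\int_{-\infty}^0|yq|\,ds\le C\varepsilon .
\]
Thus on $[\alpha,\beta]$ the function $z$ differs from a monotone function by at most $C\varepsilon$. This contradicts $z(\alpha)=z(\beta)=\frac12$ and $z(s_0)\le\frac14$.
\end{proof}

\section{Monotonicity formula}\label{sec-mono}

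\subsection{A virial functional of third order}

For $y\in\mathcal S(\R)$, we define
\[
\mathcal I(y):=\frac12\la DLy,y\ra-\frac56\int_\R z^2k\,ds .
\]
The coefficient $5/6$ is chosen to produce the following cancellation.

\begin{lemma}\label{lem-grad}
We have $\mathcal I'(y)=-Dg-4zky$.
\end{lemma}

\begin{proof}
After an integration by parts, the derivative of $\int z^2k\,ds$ in the direction $\eta$ is
\[
\int_\R\big(4zk\re(\bar y\eta)-2zz'\im(\bar y\eta)+2z^2\im(\bar\eta y')\big)\,ds .
\]
From $\bar yy'=\frac12z'+ik$ we obtain
\[
z\im(\bar\eta y')=k\re(\bar y\eta)-\tfrac12z'\im(\bar y\eta),\qquad z'y=2zy'-2iky .
\]
By the first identity, the above derivative equals $6\la z^2Dy,\eta\ra$. Hence $\mathcal I'(y)=DLy-5z^2Dy$. By the second identity, $D(N(y))=5z^2Dy-4zky$. It remains to insert $Ly=N(y)-g$.
\end{proof}

For $y\in H^1$ and an arbitrary $\eta\in L^2$, we put
\[
K_\eta:=(1+\p_s)^{-1}\im(\bar y\eta)\in H^1
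\]
and
\begin{equation}\label{def-B}
\mathcal B_y(\eta):=4\int_\R zK_\eta\im(\bar y\eta)\,ds=\int_\R(4z-2z')K_\eta^2\,ds .
\end{equation}
If $f=e^{-s}G(y)$ belongs to $L^2$, then
\begin{equation}\label{Kf}
K_f=e^{-s}k .
\end{equation}
Indeed, $k'=\im(\bar yg)=(e^sK_f)'$, and both $k$ and $e^sK_f$ lie in $L^2(-\infty,0)$.

For $\mu=0$, a formal computation using Lemma \ref{lem-grad}, \eqref{eq-y} and \eqref{Kf} gives
\[
\frac{d}{dt}\mathcal I(y(t))=\|f\|_{L^2}^2+\mathcal B_y(f).
\]
This serves only as motivation. The version that we prove and use is \eqref{dV} below.

\subsection{Coercivity}

\begin{lemma}\label{lem-coer}
Let $\|y\|_{H^1}\le M$, $\kappa\in(0,1)$ and $s_0\in(-\infty,\infty]$. Assume that
\[
\la Ly,y\ra\le\sqrt{21}\,\kappa\qquad\mbox{or}\qquad\sup_{s<s_0}z(s)\le2\sqrt3\,\kappa .
\]
Then, for all $\eta\in L^2$,
\[
\mathcal B_y(\eta)\ge-\kappa^2\|\eta\|_{L^2}^2-C(M,\kappa)\|K_\eta\|^2_{L^2(s_0,\infty)} .
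\]
\end{lemma}

\begin{proof}
The form $\mathcal B_y$ is homogeneous of degree four in $y$. Replacing $y$ by $\kappa^{-1/2}y$, we see that it suffices to prove the statement with $\kappa=1$.

Write $K=K_\eta$ and $Y=\im(\bar y\eta)=K'+K$. Let $c$ be a bounded, absolutely continuous real function with $c'\in L^1$. We subtract $0=\int(cK^2)'\,ds$ from \eqref{def-B} and use $|Y|\le\sqrt z\,|\eta|$. This gives
\begin{equation}\label{ric}
\begin{split}
\mathcal B_y(\eta)&=\int_\R\big(2(2z-c)KY+(2c-c')K^2\big)\,ds\\
&\ge-\|\eta\|_{L^2}^2+\int_\R\big(2c-c'-z(c-2z)^2\big)K^2\,ds .
\end{split}
\end{equation}
To choose $c$, we note that $m^3-z(3m-4z)^2=(m-z)(m-4z)^2$. Therefore
\begin{equation}\label{cheb}
z(3m-4z)^2\le m^3\qquad\mbox{if $z\le m$}.
\end{equation}

Suppose first that $z\le2\sqrt3$ for $s<s_0$. We take $c=3\sqrt3$. By \eqref{cheb} with $m=2\sqrt3$, we have $z(c-2z)^2\le6\sqrt3=2c$ for $s<s_0$. For $s\ge s_0$, the coefficient of $K^2$ in \eqref{ric} is bounded. This proves the claim.

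Suppose next that $\la Ly,y\ra\le\sqrt{21}$. Put $v:=|y|$ and
\[
m(s):=\sqrt{21}-\int_{-\infty}^s\big(v'-\tfrac12v\big)^2\,d\sigma,\qquad c:=\tfrac67(m+z).
\]
Since $\int_\R(v'-v/2)^2\,ds\le\la Ly,y\ra$, we have
\[
\sqrt{21}\ge m(s)\ge\int_s^\infty\big(v'-\tfrac12v\big)^2\,d\sigma
=z(s)+\int_s^\infty\big(v'+\tfrac12v\big)^2\,d\sigma\ge z(s).
\]
Furthermore, $c'=\frac67\big(2z-(v'-\frac32v)^2\big)\le\frac{12}7z$. Hence, by \eqref{cheb},
\[
z(c-2z)^2=\tfrac4{49}z(3m-4z)^2\le\tfrac4{49}m^3\le\tfrac{12}7m\le2c-c' .
\]
So the last integral in \eqref{ric} is nonnegative.
\end{proof}

\begin{remark}
The lemma fails without a size condition. If $z'>2z$ on some interval, then $\mathcal B_y$ takes negative values by \eqref{def-B}, and we may multiply $y$ by a large constant.
\end{remark}

\subsection{A bounded functional on the energy space}

Let $R\ge10$ be a large parameter. For $|\im\tau|<R$, we define
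\[
a(\tau):=c_R\int_0^\tau\Big(1+\frac{\sigma^2}{R^2}\Big)^{-\frac34}d\sigma,\qquad
b(\tau):=\frac{\tau-a(\tau)}{\tau^2+\frac14},
\]
where $c_R=1+O(R^{-2})$ is determined by $a(i/2)=i/2$. Both functions are odd, holomorphic, and real on $\R$. We shall use the norms
\[
\|\eta\|_{\sigma,R}:=\big\|(1+R^{-2}D^2)^{\sigma/2}\eta\big\|_{L^2},\qquad
\|\eta\|_R:=\|\eta\|_{-3/4,R}\ge\|\eta\|_{H^{-3/4}} .
\]

\begin{lemma}\label{lem-symb}
The functions $a$ and $b$ are bounded in $\{|\im\tau|\le2\}$. For real $\tau$, and with an absolute constant $C$,
\begin{align}
-\im a(\tau-i)&\ge\Big(1-\frac CR\Big)\Big(1+\frac{\tau^2}{R^2}\Big)^{-\frac34},\label{sym-a}\\
\Big|b(\tau-i)-\frac{\tau}{\tau^2+R^2}\Big|&\le\frac{CR}{\tau^2+R^2}.\label{sym-b}
\end{align}
\end{lemma}

\begin{proof}
For real $\tau$ and $|\xi|\le2$, we have
\[
a'(\tau+i\xi)=\big(1+O(R^{-1})\big)(1+\tau^2/R^2)^{-3/4}.
\]
Hence $|a|\le CR$ in the strip, and $b$ is bounded there. Since $-\im a(\tau-i)=\int_0^1\re a'(\tau-i\xi)\,d\xi$, we obtain \eqref{sym-a}.

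If $|\tau|\le R$, then $|(\tau-i)-a(\tau-i)|\le C(1+|\tau|)^3R^{-2}$. So both terms on the left of \eqref{sym-b} are $O(R^{-1})$. If $|\tau|\ge R$, both terms equal $\tau^{-1}+O(R\tau^{-2})$.
\end{proof}

Our Lyapunov functional is
\[
\mathcal V(y):=\mathcal I(y)-\frac12\la b(D)g,g\ra .
\]
We expand $g=-Ly+N(y)$ and use $Lb(D)=D-a(D)$ and $\la Dy,N(y)\ra=\int z^2k\,ds$. The terms of third order cancel, and we find
\begin{equation}\label{Vexp}
\begin{split}
\mathcal V(y)&=\frac12\la a(D)Ly,y\ra-\la a(D)y,N(y)\ra\\
&\quad-\frac12\la b(D)N(y),N(y)\ra+\frac16\int_\R z^2k\,ds .
\end{split}
\end{equation}
This formula extends $\mathcal V$ to a continuous polynomial on $H^1$. In particular, $\mathcal V$ is smooth, and it is bounded on bounded sets. By Lemma \ref{lem-grad} and $G'(y)=-L+V$,
\begin{equation}\label{Vgrad}
\mathcal V'(y)=-a(D)g-4zky-Vb(D)g .
\end{equation}
By density, \eqref{Vgrad} holds in $H^{-1}$ for all $y\in H^1$.

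The last term in \eqref{Vgrad} is the price of the correction. The next lemma shows that it is small.

\begin{lemma}\label{lem-pot}
If $\|y\|_{H^1}\le M$ and $\eta\in L^2$, then
\[
|\la Vb(D-i)\eta,i\eta\ra|\le C(M)R^{-1}\|\eta\|_R^2 .
\]
\end{lemma}

\begin{proof}
Write $b(D-i)=D(D^2+R^2)^{-1}+E$. By \eqref{sym-b}, $\|E\eta\|_{1,R}\le CR^{-1}\|\eta\|_{-1,R}$. Since $V\in H^1$ and $\|\xi\|_{L^\infty}\le CR^{1/2}\|\xi\|_{1,R}$, we also have $\|V\xi\|_{1,R}\le C\|\xi\|_{1,R}$ for all $\xi\in H^1$. Thus
\[
|\la VE\eta,i\eta\ra|\le CR^{-1}\|\eta\|_{-1,R}^2\le CR^{-1}\|\eta\|_R^2 .
\]
For the other part, put $p:=(1+R^{-2}D^2)^{-1}(i\eta)\in H^2$. Then $i\eta=p-R^{-2}p''$ and $D(D^2+R^2)^{-1}\eta=-R^{-2}p'$. As $V$ is symmetric, an integration by parts gives
\[
-R^{-2}\la Vp',p-R^{-2}p''\ra=\frac1{2R^2}\big(\la V'p,p\ra-R^{-2}\la V'p',p'\ra\big).
\]
We now use $V'\in L^2$ and $\|\xi\|_{L^4}^2\le CR^{1/2}\|\xi\|^2_{1/4,R}$. The absolute value of the right-hand side is at most
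\[
CR^{-3/2}\big(\|p\|^2_{1/4,R}+\|R^{-1}p'\|^2_{1/4,R}\big)\le CR^{-3/2}\|\eta\|_R^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main-diss}}

\begin{proposition}[Monotonicity formula]\label{prop-mono}
Assume the hypotheses of Theorem \ref{main-diss}. There exist $R$, $c>0$ and $C$, depending only on $M$ and $\kappa$, such that for all $t_1<t_2$ in $I$,
\begin{equation}\label{mono}
c\int_{t_1}^{t_2}\|f(t)\|_{H^{-1}}^2\,dt\le\mathcal V(y(t_2))-\mathcal V(y(t_1))+C(\mu^2+r_0^{-2})(t_2-t_1).
\end{equation}
\end{proposition}

\begin{proof}
Put $s_0:=\log r_0$. In the first two steps $\psi$ is regular, and constants do not depend on $R$ unless this is indicated.

\textbf{(Step 1).} By \eqref{Vgrad}, \eqref{shift} and \eqref{Kf},
\[
e^{-s}\mathcal V'(y)=-a(D-i)f-4zK_fy-Vb(D-i)f .
\]
This function lies in $L^2$, and its $H^{-1}$ norm is at most $C_R\|f\|_{H^{-1}}$. Since $y\in C^1(I;H^1)$, the chain rule and \eqref{eq-y} give
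\begin{equation}\label{dV}
\begin{split}
\frac d{dt}\mathcal V(y)&=\la e^{-s}\mathcal V'(y),if+i\mu zy\ra\\
&=\int_\R\big(-\im a(\tau-i)\big)|\hat f(\tau)|^2\,d\tau+\mathcal B_y(f)\\
&\quad-\la Vb(D-i)f,if\ra+\mu\la e^{-s}\mathcal V'(y),izy\ra .
\end{split}
\end{equation}
Using \eqref{sym-a}, Lemma \ref{lem-pot} and $\|zy\|_{H^1}\le C$, we obtain
\begin{equation}\label{dV2}
\frac d{dt}\mathcal V(y)\ge\Big(1-\frac CR\Big)\|f\|_R^2+\mathcal B_y(f)-C_R|\mu|\|f\|_R .
\end{equation}

\textbf{(Step 2).} We bound $\mathcal B_y(f)$ from below. Split $f=f_1+f_2$, where $\hat f_1$ is the restriction of $\hat f$ to $\{\tau^2\le R\}$. Then
\[
\|f_1\|_{L^2}^2\le(1+R^{-1})\|f\|_R^2,\qquad\|f_2\|_{H^{-3/4}}\le R^{-3/8}\|f\|_R .
\]
For any $\eta$, we have $\|K_\eta\|_{L^2}+\|K_\eta\|_{L^4}\le C\|K_\eta\|_{H^{1/4}}\le C\|\eta\|_{H^{-3/4}}$. Since $\|4z-2z'\|_{L^2}\le C$, the second expression in \eqref{def-B} yields
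\[
|\mathcal B_y(f)-\mathcal B_y(f_1)|\le CR^{-3/8}\|f\|_R^2 .
\]
By \eqref{Kf} and $\|k\|_{L^2}\le C$,
\[
\|K_{f_1}\|_{L^2(s_0,\infty)}\le\|e^{-s}k\|_{L^2(s_0,\infty)}+\|K_{f_2}\|_{L^2}\le Cr_0^{-1}+CR^{-3/8}\|f\|_R .
\]
The assumption \eqref{hyp} allows us to apply Lemma \ref{lem-coer} with $\eta=f_1$. We conclude that
\[
\mathcal B_y(f)\ge-\big(\kappa^2+CR^{-3/8}\big)\|f\|_R^2-Cr_0^{-2}.
\]
We insert this into \eqref{dV2}, fix $R$ large, and apply Young's inequality to the term with $\mu$. The result is
\[
\frac d{dt}\mathcal V(y)\ge\frac{1-\kappa^2}4\|f\|_R^2-C(\mu^2+r_0^{-2}),
\]
which gives \eqref{mono} for regular solutions.

\textbf{(Step 3).} In general, (L2) and (L3) provide regular radial solutions $\psi_n$ converging to $\psi$ in $C([t_1,t_2];X)$. For large $n$, they satisfy the hypotheses with $2M$ and $(1+\kappa)/2$ in place of $M$ and $\kappa$. We choose $R$ for these values. By Step 2, the corresponding functions $f_n$ are bounded in $L^2(t_1,t_2;H^{-1})$. They converge to $f$ as distributions, so
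\begin{equation}\label{weak}
f_n\rightharpoonup f\qquad\mbox{in $L^2(t_1,t_2;H^{-1})$}.
\end{equation}
Now \eqref{mono} follows from weak lower semicontinuity and the continuity of $\mathcal V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-diss}]
By \eqref{Vexp}, $|\mathcal V(y(t))|\le C$ on $I$. So \eqref{mono} and \eqref{eq-y} give
\begin{equation}\label{diss}
\int_I\big(\|f\|_{H^{-1}}^2+\|h\|_{H^{-1}}^2\big)\,dt\le C\big(1+(\mu^2+r_0^{-2})|I|\big).
\end{equation}
For a regular solution, $h=|x|^{3/2}\p_t\psi$, and hence
\[
|x|^{3/2}\p_t\mathcal A\psi=3\big(\tfrac32+\p_s\big)^{-1}h .
\]
This identity extends to all solutions by \eqref{weak}. It shows that $\|\p_t\mathcal A\psi\|_{L^2(\R^3)}\le C\|h\|_{H^{-1}}$.
\end{proof}

\section{Scattering of the residual}\label{sec-scat}

Let $S(t)$ be the group on $H^1$ which corresponds to $e^{it\Delta}$. It is unitary for the inner product $\la L\cdot,\cdot\ra$. Hardy's inequality, the dispersive estimate and a density argument show that $\|S(t)\varphi_0\|_{L^2}\to0$ as $t\to\infty$. By interpolation with the $H^1$ bound,
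\begin{equation}\label{free-decay}
\lim_{t\to\infty}\big(\|S(t)\varphi_0\|_{L^2}+\|S(t)\varphi_0\|_{L^\infty}\big)=0\qquad\mbox{for all $\varphi_0\in H^1$}.
\end{equation}

We put
\[
P:=(D^2+4)^{-1},\qquad\zeta(t):=-Pg(t)\in H^1 .
\]
We use $P$ in place of $L^{-1}$ because \eqref{shift} applies to it.

\begin{proposition}\label{prop-scat}
Assume the hypotheses of Theorem \ref{main-diss}. Then, for all $t_1<t_2$ in $I$,
\[
\|S(-t_2)\zeta(t_2)-S(-t_1)\zeta(t_1)\|_{H^1}\le C\big(\|f\|_{L^2(t_1,t_2;H^{-1})}+|\mu|\sqrt{t_2-t_1}\big).
\]
\end{proposition}

\begin{proof}
Let $\varphi_0\in C_c^\infty(\R)$, and put $\varphi(t):=S(t)\varphi_0$, $g_0:=-L\varphi$ and $f_0:=e^{-s}g_0$. Then $e^s\p_t\varphi=if_0$. For $R$ large, \eqref{shift} and \eqref{sym-a} give
\[
\frac d{dt}\,\frac12\la a(D)L\varphi,\varphi\ra=-\la a(D-i)f_0,if_0\ra\ge\frac12\|f_0\|_{H^{-1}}^2 .
\]
Therefore,
\begin{equation}\label{free-smooth}
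\|f_0\|_{L^2(\R;H^{-1})}\le C\|\varphi_0\|_{H^1}.
\end{equation}

Suppose first that $\psi$ is regular. We have $\la L\zeta,\varphi\ra=\la Pg,g_0\ra$ and $LP=1-\frac{15}4P$. The operator $\widetilde P:=((D-i)^2+4)^{-1}$ is bounded from $H^{-1}$ to $H^1$. By \eqref{eq-y} and \eqref{shift},
\begin{align*}
\frac d{dt}\la L\zeta,\varphi\ra
&=\la\p_ty,(-L+V)Pg_0\ra-\la LPg,\p_t\varphi\ra\\
&=\big\la h,-f_0+(\tfrac{15}4+V)\widetilde Pf_0\big\ra-\big\la f-\tfrac{15}4\widetilde Pf,if_0\big\ra .
\end{align*}
The leading terms cancel, because $\la if,f_0\ra+\la f,if_0\ra=0$. Hence
\begin{equation}\label{pair}
\frac d{dt}\la L\zeta,\varphi\ra=\big\la h,(\tfrac{15}4+V)\widetilde Pf_0\big\ra+\tfrac{15}4\la\widetilde Pf,if_0\ra-\mu\la izy,f_0\ra .
\end{equation}

The integrated form of \eqref{pair} extends to a general solution. Indeed, along the approximation in \eqref{weak}, $f_n$ and $h_n$ converge weakly in $L^2(t_1,t_2;H^{-1})$, while $y_n$, $V_n$ and $\zeta_n$ converge in $C([t_1,t_2];H^1)$.

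The right-hand side of \eqref{pair} is bounded in absolute value by $C(\|f\|_{H^{-1}}+|\mu|)\|f_0\|_{H^{-1}}$. Since $\la L\zeta(t),\varphi(t)\ra=\la LS(-t)\zeta(t),\varphi_0\ra$, the claim follows from \eqref{free-smooth} and duality.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{const},
\[
4\|\nabla W\|_{L^2(\R^3)}^2=3\sqrt3\,\pi^2<4\sqrt{21}\,\pi,\qquad
4\big\||x|^{\frac12}W\big\|^2_{L^\infty(\R^3)}=2\sqrt3 .
\]
So each of (A) and (B) implies \eqref{hyp} on some interval $[t_0,T)$, for some $\kappa<1$. Under (A), we take $r_0=\infty$. In both cases (i) and (ii), the right-hand side of \eqref{diss} is finite. Thus
\begin{equation}\label{L2}
f,\ h\in L^2(t_0,T;H^{-1}).
\end{equation}
By Proposition \ref{prop-scat}, $S(-t)\zeta(t)$ converges in $H^1$ to some $\zeta_+$ as $t\to T$. We put $\ell(t):=T-t$ in case (i) and $\ell(t):=t$ in case (ii).

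\textbf{(Step 1).} We find a radiation term $y^*(t)$ such that
\begin{equation}\label{ps}
\lim_{t\to T}\|G(y(t)-y^*(t))\|_{H^{-1}}=0 .
\end{equation}

In case (i), $y(t)$ is bounded in $H^1$, and $\p_ty$ is bounded in $H^{-1}_{\rm loc}$ by \eqref{eq-y}. Hence $y(t)$ has a weak limit $y^*$ in $H^1$ as $t\to T$. We take $y^*(t):=y^*$. Since $T<\infty$, $\zeta(t)$ converges in $H^1$, and so $G(y(t))$ converges strongly in $H^{-1}$. Its limit is $G(y^*)$, because $y(t)\to y^*$ locally uniformly. Now \eqref{ps} follows from Proposition \ref{prop-ps} (ii).

In case (ii), we take $y^*(t):=S(t)\zeta_+$. By \eqref{free-decay},
\[
G(y(t))=-\big(L+\tfrac{15}4\big)\zeta(t)=-Ly^*(t)+o(1)\qquad\mbox{in $H^{-1}$},
\]
and $N(y(t)-y^*(t))-N(y(t))\to0$ in $L^2$. This gives \eqref{ps}.

\textbf{(Step 2).} By \eqref{ps} and Proposition \ref{prop-ps} (iii), every sequence $t_n\to T$ has a subsequence along which
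\begin{equation}\label{dec}
y(t_n)=y^*(t_n)+\sum_{j=1}^Je^{i\theta_j}w(\cdot-s_{j,n})+o(1)\quad\mbox{in $H^1$},\qquad s_{j+1,n}-s_{j,n}\to\infty .
\end{equation}
The function
\[
t\mapsto\frac{\la L(y(t)-y^*(t)),y(t)-y^*(t)\ra}{\la Lw,w\ra}
\]
is bounded and continuous, and by \eqref{dec} all its limit points as $t\to T$ are integers. So it converges, and $J$ does not depend on the sequence.

\textbf{(Step 3).} We claim that in any decomposition \eqref{dec}, the scales $\lambda_{j,n}:=e^{s_{j,n}}$ satisfy
\begin{equation}\label{scale}
\lambda_{j,n}=o\big(\sqrt{\ell(t_n)}\big).
\end{equation}
Fix $j$ and a real function $\chi\in C_c^\infty(\R)$ with $\la w,\chi\ra=1$. Put $\chi_n:=e^{i\theta_j}\chi(\cdot-s_{j,n})$. Then $\la y(t_n)-y^*(t_n),\chi_n\ra\to1$. By \eqref{eq-y}, for $t_0\le t<t'<T$,
\begin{equation}\label{move}
|\la y(t')-y(t),\chi_n\ra|\le C\lambda_{j,n}^{-1}\sqrt{t'-t}\,\|h\|_{L^2(t,t';H^{-1})} .
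\end{equation}
In case (i), we take $t=t_n$ and let $t'\to T$. Then \eqref{scale} follows from \eqref{L2}.

In case (ii), suppose that $\lambda_{j,n}\ge\delta\sqrt{t_n}$ along a subsequence, for some $\delta>0$. Then $\la y(t),\chi_n\ra\to0$ for each fixed $t$, and $\la y^*(t_n),\chi_n\ra\to0$ by \eqref{free-decay}. Taking $t'=t_n$ in \eqref{move}, we obtain $\delta\le C\|h\|_{L^2(t,\infty;H^{-1})}$ for every $t\ge t_0$. This contradicts \eqref{L2}.

\textbf{(Step 4).} We show that $J\le1$. Since $1/\ell$ is not integrable near $T$, \eqref{L2} provides a sequence $t_n\to T$ with $\ell(t_n)\|f(t_n)\|_{H^{-1}}^2\to0$. Suppose that $J\ge2$, and pass to a subsequence satisfying \eqref{dec}. By \eqref{scale},
\[
e^{s_{2,n}}\|f(t_n)\|_{H^{-1}}\to0 .
\]
Moreover, $y^*(t_n)\to0$ uniformly on $\{s\le s_{2,n}\}$. In case (i) this holds because $s_{2,n}\to-\infty$, and in case (ii) it follows from \eqref{free-decay}. Hence $|y(t_n)|^2$ tends to $w(0)^2=\frac34$ at $s_{1,n}$ and at $s_{2,n}$, and to $0$ at their midpoint. This contradicts Proposition \ref{prop-two}.

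\textbf{(Step 5).} In case (i), let $\psi^*$ be the radial function corresponding to $y^*$. If $\mu\ne0$, then $\psi$ is bounded in $H^1(\R^3)$ and $\p_t\psi$ is bounded in $H^{-1}(\R^3)$, so $\psi(t)\to\psi^*$ in $L^2(\R^3)$. Thus $\psi^*\in X$ for every $\mu$. If $J$ were $0$, then $\psi(t)\to\psi^*$ in $X$, and (L2) would extend $\psi$ beyond $T$. Hence $J=1$.

In case (ii), let $\phi_+$ be the radial function corresponding to $\zeta_+$. If $J=0$, then \eqref{dec} says that $\psi$ scatters, and we may take $\lambda(t)=1$.

Finally, let $J=1$. By \eqref{dec}, the distance in $H^1$ from $y(t)-y^*(t)$ to the set $\{e^{i\theta}w(\cdot-\log\lambda)\}$ tends to $0$ as $t\to T$. We choose $\theta(t)$ and $\lambda(t)$ which realize this distance up to $o(1)$. Step 3 applies to these parameters along a subsequence of any $t_n\to T$. Therefore $\lambda(t)=o(\sqrt{\ell(t)})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
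(i) The assumption implies (A) by the triangle inequality. Suppose that $\psi$ is forward global and $J=0$. Since $Lw=w^5$, \eqref{free-decay} shows that $\la Ly(t),e^{i\theta}w(\cdot-\sigma)\ra\to0$ uniformly in $\theta$ and $\sigma$. So the lower limit of $\dist_{\dot H^1}(\psi(t),\mathcal O(W))$ is at least $\|\nabla W\|_{L^2(\R^3)}$, contrary to the assumption.

(ii) The functional $\mathcal V$ is continuous, and it is invariant under translations and phase rotations. In either situation, we can therefore let $t_1$ and $t_2$ tend to the two ends of $I_{\max}$ in such a way that $\mathcal V(y(t_2))-\mathcal V(y(t_1))\to0$. By \eqref{mono}, $f$ vanishes identically. The claim follows from \eqref{eq-y} and Proposition \ref{prop-ps} (i).
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop-ps}}\label{app}

(i) The function $y$ is a smooth solution to $y''=y/4-z^2y$. The quantities $k$ and $|y'|^2-z/4+z^3/3$ are constant and integrable, so they vanish. At a maximum point of $z$, we have $\bar yy'=z'/2+ik=0$. Hence $y'=0$ and $z=\sqrt3/2$ there. The same holds for $w$, and uniqueness for the ordinary differential equation gives the claim.

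(ii) The functions involved are uniformly bounded, so
\[
|N(y+\eta_n)-N(y)-N(\eta_n)|\le C|y||\eta_n| .
\]
Since $\eta_n\to0$ pointwise, the right-hand side tends to $0$ in $L^2$ by dominated convergence.

(iii) We have $\la Ly_n,y_n\ra\le\|y_n\|_{L^\infty}^4\|y_n\|_{L^2}^2+o(1)$. If $\|y_n\|_{L^\infty}\to0$, then $y_n\to0$ in $H^1$, and we take $J=0$.

Otherwise, along a subsequence, suitable translates of $y_n$ converge weakly to a nonzero function. This limit solves $G=0$. By (i), after adjusting the translations, we have $y_n(\cdot+s_{1,n})\rightharpoonup e^{i\theta_1}w$. Put $y_n^1:=y_n-e^{i\theta_1}w(\cdot-s_{1,n})$. By (ii), $G(y_n^1)\to0$ in $H^{-1}$. By weak convergence,
\[
\la Ly_n^1,y_n^1\ra=\la Ly_n,y_n\ra-\la Lw,w\ra+o(1).
\]
We repeat the argument with $y_n^1$. The last identity shows that the process stops after finitely many steps. At each stage, the remainder converges weakly to $0$ after each of the translations already used. Hence $|s_{j,n}-s_{l,n}|\to\infty$ for $j\ne l$, and it remains to order the translations along a subsequence. \qed

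\end{document}
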